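\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Prob}{Prob}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{quest}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\lambda}
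\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Trace polynomials and the length spectrum]
{Trace polynomials on $\SL(2)$ and multiplicities in the length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a free group, or in the fundamental group of a closed
orientable hyperbolic surface, almost every conjugacy class is determined
by its trace function on $\SL(2)$, up to inversion and, in rank or genus
two, the hyperelliptic involution. It follows that on almost every compact
hyperbolic surface the closed geodesics involved in any other coincidence
of lengths have density zero. In particular, almost every closed surface
of genus at least three has $(1+o(1))e^R/2R$ distinct lengths below $R$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Multiplicities in the length spectrum of a hyperbolic surface matter in
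spectral geometry, in the theory of Kleinian groups and in quantum chaos;
see \cite{Bu}, \cite{An} and \cite{BGGS} for these three points of view.
Two closed geodesics may have the same length for one of two reasons. The
coincidence may depend on the metric, as happens on a massive scale for
arithmetic surfaces. Or it may be \emph{stable}, that is, persist under all
deformations of the metric. The second case occurs when two elements of the
fundamental group have the same trace in every representation into
$\SL(2,\BC)$.

Some stable coincidences are obvious. A geodesic has the same length as its
inverse and, on a surface with a hyperelliptic symmetry common to all
metrics, as its image under this symmetry. About the others, the following
is known.

\begin{itemize}
\item A free group contains arbitrarily large sets of pairwise
non-conjugate words with the same trace polynomial (Horowitz \cite{Ho}).
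Hence the length spectrum of \emph{every} closed hyperbolic surface has
unbounded multiplicities (Randol \cite{Ra}).
\item Further constructions and necessary conditions were given by Anderson
\cite{An}, Leininger \cite{Le}, and Kapovich, Levitt, Schupp and Shpilrain
\cite{KLSS}. No classification is known. For quantitative questions on
traces of words see \cite{LLM}, \cite{Ka}.
\item Ginzburg and Rudnick \cite{GR} ruled out non-obvious coincidences for
words $x^{a_1}y^{b_1}\cdots x^{a_n}y^{b_n}$ under non-degeneracy conditions
on the exponents. These conditions require distinct exponents, so such
words have density zero.
\item In genus at least three, Hao \cite{Ha} showed that the number of
distinct traces up to $n$ grows faster than $n^{2-\ep}$ for a set of
surfaces of positive volume. In terms of lengths up to $R$, this is a lower
bound $e^{(1-\ep/2)R}$.
\end{itemize}

This leaves open the basic statistical question.

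\begin{quest}\label{q:main}
Do the non-obvious stable coincidences affect only a vanishing proportion
of closed geodesics?
\end{quest}

An affirmative answer is a working assumption in the semiclassical
literature, where a generic system is taken to have mean multiplicity two
(see \cite{BGGS}). We know of no earlier proof that even a positive
proportion of geodesics, or of words in $F_2$, avoid such coincidences.

Our main result (Theorem \ref{main}) answers Question \ref{q:main} in the
affirmative, with a power saving. It covers free groups and all compact
orientable hyperbolic surfaces, closed or with geodesic boundary. As a
consequence we obtain the asymptotics of the number of distinct lengths on
almost every surface, and of the number of distinct trace polynomials.

The starting point is the method of Bandman and Kunyavski\u\i\ \cite{BK},
who use it to study equidistribution of word maps on $\SL(2,q)$. They
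expand the trace polynomial in one of its variables. The leading
coefficient is a product of factors, one for each syllable of the word (see
also \cite{Ho}, \cite{BG}). Its orders of vanishing at special values of
the other variables then count the syllables of each kind. This gives the
syllables but not their order.

To recover the order, we follow a zero of the leading coefficient into the
lower terms. The trace becomes the determinant of a periodic Jacobi matrix
with a small off-diagonal parameter $q$, and a rare syllable gives rise to
a zero which is a power series in $q$. This series depends on the syllables
at distance $n$ roughly at order $q^n$. The picture is borrowed from
localization at large disorder \cite{FS}, although we use no results from
that theory. The series records only the \emph{sum} of a left and a right
contribution, and the main work is to separate the two.

The results are stated in Section \ref{results}. In Section \ref{proofs} we
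prove that a word satisfying some explicit regularity conditions is
determined, among such words, by its trace. We show that these conditions
are generic for free groups in Section \ref{sec:gen}, and for closed
surfaces in Section \ref{sec:closed}.

\section{Main results}\label{results}

We consider a group $\Gamma$ with a length $\|\ga\|$ on its conjugacy
classes, in one of three settings. In each of them $r\ge2$.

\begin{itemize}
\item[(a)] $\Gamma$ is free of rank $r$, and $\|\ga\|$ is the length of a
cyclically reduced representative in a fixed basis.
\item[(b)] $\Gamma=\pi_1(X)$ is free of rank $r$, where $X$ is a compact
orientable hyperbolic surface with non-empty geodesic boundary, and
$\|\ga\|$ is the length of the closed geodesic.
\item[(c)] $\Gamma=\pi_1(X)$, where $X$ is a closed orientable hyperbolic
surface of genus $r$, and $\|\ga\|$ is the length of the closed geodesic.
\end{itemize}

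Let $\cC_R$ be the set of nontrivial conjugacy classes with $\|\ga\|\le R$.
We have
\begin{equation}\label{count}
\#\cC_R\asymp e^{\delta R}/R ,
\end{equation}
where $\delta=\log(2r-1)$ in (a), $\delta$ is the critical exponent in (b),
and $\delta=1$ in (c). More precisely, in (b) and (c) the prime geodesic
theorem gives $\#\cC_R\sim e^{\delta R}/\delta R$ (see \cite{La} and
\cite{Bu}, respectively). Implied constants may depend on $\Gamma$ and
$\|\cdot\|$, and $R$ is always assumed to be large.

\begin{definition}
Two conjugacy classes $\ga,\ga'$ are \emph{equivalent} if
$\tr\rho(\ga)=\tr\rho(\ga')$ for all $\rho\in\Hom(\Gamma,\SL(2,\BC))$.
\end{definition}

For $r=2$, let $\iota$ denote the automorphism $x\mapsto x^{-1}$,
$y\mapsto y^{-1}$ of the free group in (a) and (b), and the hyperelliptic
involution in (c). It is classical that $\ga$ is equivalent to $\ga^{-1}$
and, for $r=2$, to $\iota\ga$.

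\begin{definition}
The \emph{obvious companions} of $\ga$ are $\ga^{\pm1}$ if $r\ge3$, and
$\ga^{\pm1}$, $\iota\ga^{\pm1}$ if $r=2$. Accordingly, put $d=2$ if
$r\ge3$ and $d=4$ if $r=2$. We call $\ga$ \emph{rigid} if its $d$ obvious
companions are distinct and no other class is equivalent to $\ga$.
\end{definition}

\begin{theorem}\label{main}
In each of the settings {\rm(a), (b), (c)}, the proportion of classes in
$\cC_R$ which are not rigid is $O(R^{-1/20})$.
\end{theorem}

\begin{corollary}\label{cor:spec}
Fix a compact orientable surface of negative Euler characteristic. Let $X$
be a point of its Teichm\"uller space $($with free boundary lengths$)$
outside a certain countable union of proper real-analytic subsets. Then all
but a proportion $O(R^{-1/20})$ of the closed geodesics on $X$ of length at
most $R$ share their length only with their obvious companions. The number
of distinct lengths up to $R$ is asymptotic to
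$$
\frac{e^{\delta R}}{d\,\delta R}.
$$
For closed surfaces this is $e^R/4R$ in genus $2$ and $e^R/2R$ in every
higher genus.
\end{corollary}

\begin{corollary}\label{cor:poly}
The number of distinct trace polynomials of cyclically reduced words of
length $L$ in $F_2$ is $(1+O(L^{-1/20}))\,3^L/4L$.
\end{corollary}

\section{Proofs}\label{proofs}

Let $F$ be free of rank $r$ with basis $x,y,z,\dots$ (there is no $z$ if
$r=2$). The letters other than $x^{\pm1}$ are called \emph{main}. A
\emph{link} is a triple $(s,a,s')$, where $s,s'$ are main letters,
$a\in\BZ$, and $sx^as'$ is reduced. Its \emph{height} is $|a|$.

We identify conjugacy classes of $F$ with cyclically reduced cyclic words.
A cyclic word $w$ which is not a power of $x$ is a cyclic chain of links
$$
w_i=(s_i,a_i,s_{i+1}),\qquad i\in\BZ/N .
$$
The indices $i$ are called \emph{sites}. If $r=2$, then $\iota w^{-1}$ is
$w$ read backwards, and we call it the \emph{reverse} of $w$.

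\subsection{The trace as a continuant}

Take an indeterminate $\tau_s$ for each main letter $s\ne y^{\pm1}$, and
put $\BF=\BQ(\tau_s)$. Let $\BL$ be the field of Puiseux series in $q$ over
the algebraic closure of $\BF$. It is algebraically closed. Denote by $\nu$
its valuation, with $\nu(q)=1$, by $\cO$ the valuation ring, and by
$\bar t$ the residue of $t\in\cO$. For $\la\in\BL$ put
$$
P(y)=0,\qquad P(y^{-1})=\la,\qquad P(s)=\tau_s\quad(s\ne y^{\pm1}),
$$
and define the \emph{value} of a link by
$$
t(s,a,s')=a+P(s')-P(s^{-1}).
$$
For a sequence $A=(t_1,\dots,t_n)$ put
$$
M(A)=\prod_{i=1}^n\begin{pmatrix}t_i&-q\\1&0\end{pmatrix},
$$
$$
K(A)=M(A)_{11},\qquad
m^+(A)=\frac{M(A)_{21}}{K(A)},\qquad m^-(A)=-\frac{M(A)_{12}}{qK(A)} .
$$
Reversing $A$ preserves $K$ and interchanges $m^+$ and $m^-$. Changing the
signs of all $t_i$ multiplies $K$ by $\pm1$. We apply this notation to
chains of links through their values, and put
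$\Delta_w(\la)=\tr M(w_0,\dots,w_{N-1})$. This is a polynomial in $\la$.

\begin{lemma}\label{lem:trace}
Equivalent cyclic words $w,v$ have the same number $N$ of links, and
$\Delta_w$, $\Delta_v$ have the same zeros in $\BL$.
\end{lemma}

\begin{proof}
Put
$$
U(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
S=\begin{pmatrix}0&-q^{1/2}\\q^{-1/2}&0\end{pmatrix}.
$$
Define $\rho_\la\colon F\to\SL(2,\BL)$ by $\rho_\la(x)=U(1)$ and
$\rho_\la(s)=U(P(s))\,S\,U(-P(s^{-1}))$ for the other generators $s$. Since
$S^{-1}=-S$, the last formula holds up to sign for all main letters. Since
$U(t)S=q^{-1/2}M(t)$, we get
$$
\tr\rho_\la(w)=\pm q^{-N/2}\Delta_w(\la).
$$
Equivalence is an identity between integer polynomials, so it holds over
$\BL$. For $\la=1/2$ the values of all links are units. Then $\Delta_w$ is
a unit and $\nu(\tr\rho_\la(w))=-N/2$. Both assertions follow.
\end{proof}

\begin{remark}\label{rem:length}
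Equivalent classes have the same length $\|\cdot\|$. In (a), apply the
lemma with each generator in the role of $x$ (for powers of $x$ put $N=0$).
In (b) and (c), use a lift of the holonomy to $\SL(2,\BR)$.
\end{remark}

\begin{remark}\label{rem:sym}
Inverting $w$ reverses the sequence of values and changes their signs. For
$r=2$, passing to the reverse of $w$ just reverses this sequence.
\end{remark}

\begin{definition}
A non-empty sequence $A$ of elements of $\cO$ is \emph{tame} if $K(A)\ne0$
and
$$
M(A)\in K(A)\begin{pmatrix}1&q\cO\\ \cO&q\cO\end{pmatrix}.
$$
\end{definition}

A single unit is tame. For tame $A$ we have $m^\pm(A)\in\cO$ and
$\tr M(A)\ne0$.

\begin{lemma}\label{lem:tame}
\begin{enumerate}
\item[(i)] If $A$ and $B$ are tame, then so is $AB$, and
$K(AB)\in K(A)K(B)(1+q\cO)$.
\item[(ii)] If $A$ is tame of length $n$, and each of $Y,Y'$ is tame or
empty, then
$$
m^+(AY)-m^+(AY')\in
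\frac{q^n}{K(A)^2}\bigl(m^+(Y)-m^+(Y')\bigr)(1+q\cO).
$$
The same holds for $m^-$, with $A$ placed on the right.
\item[(iii)] If a sequence $B$ in $\cO$ begins with $H$ units and ends with
$H$ further units, and $\nu(K(B))\le H$, then $B$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (i) is a matrix multiplication. For (ii), write
$M(A)=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$. Then
$m^+(AY)$ is the value at $m^+(Y)$ of the function $f(m)=(c+em)/(a+bm)$,
and
$$
f(m)-f(m')=\frac{(m-m')\det M(A)}{(a+bm)(a+bm')}.
$$
Here $\det M(A)=q^n$, $a=K(A)$ and $b\in qK(A)\cO$.

For (iii), write $B=ACA'$, where $A$ and $A'$ consist of $H$ units each. By
(i) they are tame, and $K(A)$, $K(A')$ are units. Since $\det M(A)=q^H$,
the second row of $M(A)$ is $m^+(A)$ times the first, modulo $q^H$. Hence
$$
M(B)_{21}\in m^+(A)K(B)+q^H\cO\subset K(B)\cO .
$$
Likewise, the second column of $M(A')$ is $-qm^-(A')$ times the first, plus
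the column $(0,q^H/K(A'))^{\mathsf T}$. The second column of $M(AC)$ is
divisible by $q$. So the second column of $M(B)$ is $-qm^-(A')$ times the
first, modulo $q^{H+1}$. It is therefore divisible by $qK(B)$.
\end{proof}

\subsection{Regular words}

\begin{notation}\label{not}
Fix $\kappa>0$; it will be chosen in Sections \ref{sec:gen} and
\ref{sec:closed}. Put
$$
T=\frac{\log R}{\kappa},\qquad H=\lceil R^{1/1000}\rceil,\qquad
Q=\lceil R^{1/20}\rceil,\qquad k_0=\lceil 0.55\,T\rceil .
$$
Choose a prime $p\in[0.94\,T,\,0.95\,T]$ and put $b=p-k_0$. Thus
$0.39\,T-1\le b<k_0<p$. Let $I$ be the set of integers in $[T/100,\,T/50]$.
The \emph{key} is the chain of three links
$$
(s^*,0,y),\quad(y,k_0,y),\quad(y,-b,y),
$$
where $s^*=y$ if $r=2$, and $s^*=z$ if $r\ge3$.
\end{notation}

Let $k$ be a positive integer, and let $\la\in\cO$ have residue $k$. The
value of a link is then a unit, except for the two \emph{$k$-links}
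$(y,k,y)$ and $(y^{-1},-k,y^{-1})$, whose values are $\pm(k-\la)$.

Surround each $k$-link of $w$ by the interval of sites of radius $H$, and
merge intervals that overlap. The resulting disjoint intervals are the
\emph{$k$-blocks} of $w$. A site is \emph{$k$-free} if it lies in no
$k$-block. A $k$-link is \emph{isolated} if its block contains no other
$k$-link.

The block of an isolated $k$-link has the form $B=A_-t_0A_+$, where
$t_0=\pm(k-\la)$ and each $A_\pm$ consists of $H$ units. We have
\begin{equation}\label{phi}
K(B)=K(A_-)K(A_+)\varphi(\la),\qquad
\varphi(\la)=t_0-qm^+(A_+)-qm^-(A_-).
\end{equation}
The functions $m^\pm(A_\pm)$ are quotients of polynomials in $\la$ over
$\BF[q]$, and their denominators are units. Hence
$\nu(\varphi(\la)-\varphi(\la'))=\nu(\la-\la')$ for all $\la,\la'$ with
residue $k$. Successive approximation gives a zero
$\la_0\in k+q\BF[[q]]$ of $\varphi$, and
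\begin{equation}\label{root}
\nu(K(B))=\nu(\varphi(\la))=\nu(\la-\la_0).
\end{equation}
We call $\la_0$ the \emph{root} of the isolated link. It depends only on
the links of $B$.

\begin{definition}\label{def:reg}
A cyclic word $w$ with $N\ge R^{0.99}$ links is \emph{regular} if the
following conditions hold.
\begin{enumerate}
\item[(R1)] Any two links of height at least $k_0$ are more than $2Q$ sites
apart.
\item[(R2)] If a link of height at least $k_0$ is adjacent to a link of
height at least $b$, then all remaining links within distance $Q$ of the
former have height less than $b/2$.
\item[(R3)] Among any $\lceil R^{1/200}\rceil$ consecutive links, at most
$400$ have height at least $T/100$.
\item[(R4)] For every $k\in I$, any $\lceil R^{3/100}\rceil$ consecutive
links include an isolated $k$-link.
\item[(R5)] Let $k\in I\cup\{k_0\}$, and let $\la_0$ be the root of an
isolated $k$-link. Then every other $k$-block $B$ satisfies $\nu(K(B))<H$
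at $\la=\la_0$.
\item[(R6)] Some obvious companion of $w$ contains the key.
\end{enumerate}
\end{definition}

By Remark \ref{rem:sym}, the obvious companions of a regular word are
regular. By (R3), for $k\in I\cup\{k_0\}$ every $k$-block contains at most
$400$ $k$-links, and any $\lceil R^{1/200}\rceil$ consecutive sites include
a $k$-free one.

\begin{lemma}\label{lem:zero}
Let $w$ be regular and $k\in I\cup\{k_0\}$. Let $w_i$ be an isolated
$k$-link with value $t_0$ and root $\la_0$. Put
$$
W=(w_{i+1},\dots,w_{i+N-1}),\qquad
\mathbb D=\{\la\in\BL:\nu(\la-\la_0)\ge H\}.
$$
\begin{enumerate}
\item[(i)] For $\la\in\mathbb D$, every $k$-block $B$ not containing $i$ is
tame, and $\nu(K(B))<H$. Every non-empty interval of $W$ which cuts no such
block is tame.
\item[(ii)] The polynomial $\Delta_w$ has a zero in $\mathbb D$. At every
such zero,
\begin{equation}\label{eq:zero}
m^+(W)+m^-(W)=t_0/q .
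\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
As $K(B)$ is a polynomial in $\la$ over $\cO$, the inequality in (R5) holds
throughout $\mathbb D$. So (i) follows from Lemma \ref{lem:tame}(iii) and
(i). In particular, $K(W)$ has no zero in $\mathbb D$. Multiplying out the
trace gives
$$
\Delta_w=K(W)\,\psi(\la),\qquad \psi(\la)=t_0-qm^+(W)-qm^-(W),
$$
and \eqref{eq:zero} follows.

By Lemma \ref{lem:tame}(ii) with $Y'$ empty, we have
$\nu(\psi-\varphi)\ge H+1$ on $\mathbb D$, with $\varphi$ as in
\eqref{phi}. By \eqref{root}, $\nu(\psi(\la_0))>H$ and
$\nu(\psi(\la_0+q^H))=H$. A polynomial over $\BL$ with no zero in
$\mathbb D$ has constant valuation on $\mathbb D$, because each of its
linear factors does. Since $\nu(\psi)$ is not constant, $\Delta_w$ has a
zero in $\mathbb D$.
\end{proof}

\subsection{Regular words are determined by their traces}

\begin{theorem}\label{crit}
If two regular words $w$ and $v$ are equivalent, then $v$ is an obvious
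companion of $w$. The $d$ obvious companions of a regular word are
distinct.
\end{theorem}

\begin{proof}
We are free to replace $w$ and $v$ by obvious companions. So we may assume
that $w_{-1},w_0,w_1$ is the key. By (R1), all $k_0$-links of $w$ and $v$
are isolated. By Lemma \ref{lem:trace}, both words have $N$ links.

\medskip

{\bf Step 1. The word $v$ contains the key.}

\medskip

Take a zero $\la$ of $\Delta_w$ given by Lemma \ref{lem:zero} for the link
$w_0$. It has residue $k_0$, and $\Delta_v(\la)=0$ as well.

Suppose that all $k_0$-blocks $B$ of $v$ satisfy $\nu(K(B))\le H$ at $\la$.
Then $v$, cut open at a free site, is tame, so $\Delta_v(\la)\ne0$. Hence
some $k_0$-link of $v$ has its root $\la_0'$ satisfying
$\nu(\la-\la_0')>H$, and Lemma \ref{lem:zero} applies to this link. After
inverting $v$ if necessary and renumbering, it is $v_0=(y,k_0,y)$.

Put $W=(w_1,\dots,w_{N-1})$ and $V=(v_1,\dots,v_{N-1})$. By
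\eqref{eq:zero},
\begin{equation}\label{balance}
m^+(W)-m^+(V)=m^-(V)-m^-(W).
\end{equation}
If a tame sequence consists of a unit $t$ followed by a tame sequence, its
$m^+$ has residue $1/\bar t$. The same holds for $m^-$ at the other end.
Put $\alpha=\bar t(v_1)$ and $\beta=\bar t(v_{-1})$. Since
$\bar t(w_1)=-b-k_0=-p$, reducing \eqref{balance} gives
\begin{equation}\label{first}
\frac1\alpha+\frac1\beta=-\frac1p+\frac1{\bar t(w_{-1})}.
\end{equation}
Write $v_1=(y,a,s)$ and $v_{-1}=(s',a',y)$. Then
$$
\alpha=a-k_0+\bar P(s),\qquad \beta=a'-\bar P(s'^{-1}),
$$
and $|a|,|a'|<k_0$ by (R1).

\medskip

{\bf Case 1.} $r\ge3$. Here $\bar t(w_{-1})=-\tau$, where
$\tau=\tau_{z^{-1}}$. View \eqref{first} as an identity of rational
functions of $\tau$. The coefficient of $1/\tau$ in the Laurent expansion
at $\tau=0$ is $-1$ on the right. On the left, $1/\alpha$ contributes $0$
or $1$, and $1/\beta$ contributes $-1$ only if $\beta=-\tau$. So
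$\beta=-\tau$, and then $\alpha=-p$.

\medskip

{\bf Case 2.} $r=2$. Here $\bar t(w_{-1})=-k_0$, and $\alpha,\beta$ are
nonzero integers of absolute value less than $2p$. By \eqref{first}, one of
them is divisible by $p$. Replacing $v$ by its reverse if necessary, we
have $\alpha=\pm p$. If $\alpha=p$, then $\beta=-pk_0/(2k_0+p)$. This is
not an integer, since $2k_0+p$ is prime to $p$ and exceeds $k_0$. So
$\alpha=-p$ and $\beta=-k_0$.

\medskip

In both cases the bounds $|a|,|a'|<k_0$ force $v_1=w_1$ and
$v_{-1}=w_{-1}$.

\medskip

{\bf Step 2. The words agree at all sites $j$ with $|j|\le Q$.}

\medskip

We keep the same $\la$. By (R2), the links of both words at the sites
$2\le|j|\le Q$ have height less than $b/2$. By (R1), no other $k_0$-block
meets these sites.

Suppose that the words agree for $|j|<n$ but not for $|j|=n$, where
$2\le n\le Q$. Apply Lemma \ref{lem:tame}(ii) to both sides of
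\eqref{balance}, divide by $q^{n-1}$, and take residues. We get
\begin{equation}\label{tie}
\frac{\bar t(w_n)^{-1}-\bar t(v_n)^{-1}}{\prod_{j=1}^{n-1}\bar t(w_j)^2}
=\frac{\bar t(v_{-n})^{-1}-\bar t(w_{-n})^{-1}}
{\prod_{j=1}^{n-1}\bar t(w_{-j})^2}.
\end{equation}

Extend the $p$-adic valuation to $\BF$ by the Gauss norm. Consider an
element
$$
c+\bar P(s)-\bar P(s'),\qquad c\in\BZ,\quad|c|<b,
$$
where $c\ne0$ or $s\ne s'$. It is a $p$-adic unit. Indeed, either it
contains an indeterminate with coefficient $\pm1$, or it is a nonzero
integer of absolute value less than $b+k_0=p$.

This applies to all the residues in \eqref{tie} except $\bar t(w_1)=-p$. It
also applies to $\bar t(w_n)-\bar t(v_n)$ when $w_n\ne v_n$, because these
links begin with the same letter. Similarly, it applies to
$\bar t(w_{-n})-\bar t(v_{-n})$ when $w_{-n}\ne v_{-n}$. So the left side
of \eqref{tie} is zero if $w_n=v_n$, and has $p$-adic valuation $-2$
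otherwise. The right side is zero if $w_{-n}=v_{-n}$, and has $p$-adic
valuation $0$ otherwise. This is a contradiction.

\medskip

{\bf Step 3. The words agree everywhere.}

\medskip

Suppose not. Move to the left from the interval of Step 2 until the words
first differ, and renumber the sites. We obtain
$$
w_0\ne v_0,\qquad w_j=v_j\quad(1\le j\le2Q).
$$
Choose $k\in I$ such that
\begin{itemize}
\item the site $0$ is $k$-free in both words;
\item $\bar t(w_0)\ne\bar t(v_0)$ when $\bar\la=k$.
\end{itemize}
By (R3), the first condition excludes at most $800$ values of $k$. The
links $w_0,v_0$ end in the same letter, so the difference of their values
is a nonzero polynomial in $\la$ of degree at most one. The second
condition thus excludes at most one value. As $\#I\to\infty$, such a $k$
exists.

By (R4), $w$ has an isolated $k$-link at a site $i\in[Q/4,Q/2]$. It is also
isolated in $v$, with the same root. Take a zero $\la$ of $\Delta_w$ given
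by Lemma \ref{lem:zero} for this link; it is again a zero of $\Delta_v$.
Then \eqref{balance} holds for
$$
W=(w_{i+1},\dots,w_{i+N-1}),\qquad V=(v_{i+1},\dots,v_{i+N-1}).
$$
We compare the valuations of its two sides.

Both $W$ and $V$ end with $A_-=(w_1,\dots,w_{i-1})$, preceded by the free
site $0$. By Lemma \ref{lem:zero}(i), we may apply Lemma
\ref{lem:tame}(ii) with $A=A_-$. Since $\bar t(w_0)\ne\bar t(v_0)$, it
gives
$$
\nu\bigl(m^-(V)-m^-(W)\bigr)=i-1-2\nu(K(A_-))\le Q/2 .
$$

Next choose a site $j\in[3Q/2,7Q/4]$ which is $k$-free in $w$, and hence in
$v$. Both $W$ and $V$ begin with $A_+=(w_{i+1},\dots,w_j)$, of length at
least $Q$. By (R3), $A_+$ contains $O(QR^{-1/200})$ $k$-blocks. By Lemmas
\ref{lem:zero}(i) and \ref{lem:tame}(i), it follows that
$\nu(K(A_+))=O(HQR^{-1/200})=o(Q)$. So Lemma \ref{lem:tame}(ii) gives
$$
\nu\bigl(m^+(W)-m^+(V)\bigr)\ge Q-o(Q).
$$
This contradicts \eqref{balance}. Hence $w=v$.

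\medskip

{\bf Step 4. The obvious companions of $w$ are distinct.}

\medskip

Otherwise inversion, $\iota$ or reversal takes the cyclic word $w$ to
itself. By Remark \ref{rem:sym}, this symmetry sends the block of the
middle link of the key to a $k_0$-block with the same polynomial $K$, up to
sign. By (R5), the middle link is fixed. But inversion and $\iota$ change
the link $(y,k_0,y)$, and reversal interchanges its two neighbours, whose
heights $0$ and $b$ differ.
\end{proof}

\subsection{Deduction of the main results}

The next proposition is proved in Section \ref{sec:gen} for the settings
(a) and (b), and in Section \ref{sec:closed} for (c).

\begin{prop}\label{prop:good}
There is $\kappa>0$ with the following property. For every large $R$ there
are a homomorphism $\Phi\colon\Gamma\to F$ and a subset $\cG_R\subset\cC_R$
such that
\begin{enumerate}
\item[(i)] $\#(\cC_R\setminus\cG_R)=O(R^{-1/20})\,\#\cC_R$;
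\item[(ii)] $\Phi$ maps distinct classes in $\cG_R$ to distinct regular
cyclic words;
\item[(iii)] if $r=2$, then $\Phi\iota=\iota\Phi$ on conjugacy classes.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem $\ref{main}$]
By Remark \ref{rem:length}, $\cC_R$ is a union of equivalence classes. The
homomorphism $\Phi$ preserves equivalence. So, by Theorem \ref{crit}, an
equivalence class contains at most $d$ elements of $\cG_R$. Moreover, the
$d$ obvious companions of any $\ga\in\cG_R$ are distinct, because their
images under $\Phi$ are.

Hence an equivalence class contained in $\cG_R$ consists of rigid elements.
Any other equivalence class contains at least one element outside $\cG_R$
and at most $d$ elements inside. The number of non-rigid elements of
$\cC_R$ is therefore at most $(d+1)\,\#(\cC_R\setminus\cG_R)$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:spec}$]
The variety $\Hom(\Gamma,\SL(2,\BC))$ is irreducible. This is clear for
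free groups, and is proved in \cite{RBC} for closed surfaces. The lifts of
holonomies of hyperbolic structures form an open set of smooth real points
of this variety, so they are Zariski dense.

Suppose that $\ga$ and $\ga'$ have equal lengths in all hyperbolic
structures. Then $\tr^2\rho(\ga)=\tr^2\rho(\ga')$ for all $\rho$. By
irreducibility the traces agree up to a constant sign, and the trivial
representation shows that the sign is $+$ (cf.\ \cite{Le}). Thus, for
inequivalent classes, equality of lengths defines a proper real-analytic
subset of Teichm\"uller space. Outside the union of these subsets, two
classes have the same length if and only if they are equivalent. Now apply
Theorem \ref{main} and the prime geodesic theorem.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:poly}$]
There are $3^L/L+O(3^{L/2})$ cyclic words of length $L$ in $F_2$. By
Theorem \ref{main}, only $O(L^{-1/20}3^L/L)$ of them are not rigid. The
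rigid ones fall into equivalence classes of size $4$.
\end{proof}

\section{Generic words}\label{sec:gen}

To treat all three settings together, we first list the properties of a
random geodesic that will be used. Put $\Lambda=(\log R)^4$.

\begin{definition}\label{def:source}
A \emph{source} consists of the following data, for each large $R$.
\begin{itemize}
\item A countable set of \emph{symbols}. Each symbol carries a non-empty
chain of at most $\Lambda$ links, called its \emph{list}.
\item A random sequence of symbols $\sigma_1,\sigma_2,\dots$, whose lists
fit together into an infinite chain of links.
\item A homomorphism $\Phi\colon\Gamma\to F$, and a subset
$\cC'_R\subset\cC_R$ whose complement has proportion $O(1/R)$.
\item For each $\ga\in\cC'_R$, a cyclic sequence of $J$ symbols, with
$R^{0.99}\le J=O(R)$, whose lists fit together into the cyclic word
$\Phi(\ga)$. We call it the \emph{code} of $\ga$.
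\end{itemize}
We say that $\ga$ \emph{falls into} an event $E$ if its code can be cut
open into a string such that $E$ holds whenever $\sigma_1,\dots,\sigma_J$
is this string. We require the following, with constants independent of $R$
and of the past.
\begin{enumerate}
\item[(S1)] The proportion of classes that fall into $E$ is $O(R\Prob(E))$.
\item[(S2)] Fix $j$, and let $h_1,\dots,h_j\ge5$. Given any past, the
probability that the next list contains $j$ distinct links of heights at
least $h_1,\dots,h_j$ is $O(e^{-\kappa(h_1+\dots+h_j)})$.
\item[(S3)] Fix $j$, and let $\omega=s_0x^{a_1}s_1\cdots x^{a_j}s_j$ be a
chain of $j$ links with $|a_i|\le T$. Given any non-empty past, there is a
string of $j+2$ symbols that comes next with probability at least a
constant times $e^{-\kappa\sum|a_i|}$. Its lists contain the chain
$\omega$, and all their other links have height at most $4$.
\end{enumerate}
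\end{definition}

\begin{prop}\label{prop:source}
For any source, $\Phi(\ga)$ is regular for all but a proportion
$O(R^{-1/20})$ of the classes $\ga\in\cC'_R$.
\end{prop}

\begin{proof}
We have $N\ge J\ge R^{0.99}$. Recall that $e^{-\kappa\theta T}=R^{-\theta}$.
Below, $c$ denotes various positive constants.

\medskip

{\bf Step 1. Conditions (R1)--(R3).}

\medskip

A violation of one of these conditions consists of boundedly many high
links in a short interval. Cut the code open at the symbol containing the
first of them. Since lists are non-empty, the number of choices for the
symbol containing each further link is bounded by the length of the
interval. For (R2), two of the three links are adjacent, so there are
$O(Q)$ choices in all. Applying (S2) symbol by symbol, and then (S1), we
bound the three proportions by constants times
$$
RQ\,R^{-1.1},\qquad RQ\,e^{-\kappa(p+b/2)}=O(RQ\,R^{-1.135}),\qquad
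R\cdot R^{400/200}R^{-401/100}.
$$
Each of these is $O(R^{-1/20})$.

\medskip

{\bf Step 2. Conditions (R6) and (R4).}

\medskip

By (S3), given any non-empty past, the next five lists contain the key with
probability at least $ce^{-\kappa p}\ge cR^{-0.95}$. So the first
$\lfloor R^{0.99}\rfloor$ lists miss the key with probability
$O(\exp(-cR^{0.04}))$. By (S1), condition (R6) fails for a negligible
proportion of classes.

Suppose that (R4) fails for some $k\in I$ and some interval. Cut the code
open at the symbol containing the first link of the interval. The symbols
with indices from $2$ to $\lfloor R^{3/100}/\Lambda\rfloor$ have their
lists inside the interval. Divide them into at least $R^{0.028}$ groups of
$4H+3$ symbols. Call a group successful if its three middle symbols form
the string given by (S3) for $\omega=yx^ky$, and its other $4H$ lists
contain no link of height at least $T/100$. A successful group contains an
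isolated $k$-link.

Since $HR^{-1/100}\to0$, conditions (S2) and (S3) show that a group is
successful with conditional probability at least
$ce^{-\kappa k}\ge cR^{-0.02}$. So all groups fail with probability at most
$\exp(-cR^{0.008})$. It remains to sum over $k$ and apply (S1).

\medskip

{\bf Step 3. Condition (R5).}

\medskip

We may assume (R3). Fix $\la_0\in k+q\BF[[q]]$. Let $t_1,t_2,\dots$ be the
values at $\la_0$ of the links of a $k$-block $B$; they lie in $\BF[[q]]$.
Put $K_n=K(t_1,\dots,t_n)$, with $K_0=1$ and $K_{-1}=0$, so that
$K_n=t_nK_{n-1}-qK_{n-2}$. Define
$$
D_n=\min\{\nu(K_n),\,1+\nu(K_{n-1})\},\qquad D_0=0 .
$$
If $\nu(K_{n-1})>D_{n-1}$, then $\nu(K_n)=D_{n-1}$ and $D_n=D_{n-1}$. If
$\nu(K_{n-1})=D_{n-1}$, then $D_n=D_{n-1}$ unless
\begin{equation}\label{rise}
\bar t_n=\overline{qK_{n-2}/K_{n-1}} ,
\end{equation}
in which case $D_n=D_{n-1}+1$. In the last case we call $n$ a \emph{rise}.
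Two facts follow.
\begin{itemize}
\item Given $t_1,\dots,t_{n-1}$, at most one residue $\bar t_n$ produces a
rise.
\item If $n$ is not a rise, then $\nu(K_n)=D_n$ and $qK_{n-1}/K_n$ has
residue $0$. So every maximal run of consecutive rises begins at a
$k$-link.
\end{itemize}

Put $h=\lfloor H/400\rfloor$, and suppose that every run of rises is
shorter than $h$. The block contains at most $400$ $k$-links and ends with
$H$ other links. So there are fewer than $H$ rises in all, and the last
site is not a rise. Thus $\nu(K(B))<H$. A violation of (R5) therefore
yields $h$ consecutive rises in $B$, where $\la_0$ is the root of another
block $B_0$.

Cut the code open at the symbol containing the first link of $B_0$. The run
of rises comes after $B_0$ and contains $3G$ consecutive complete lists,
where $G=\lfloor h/4\Lambda\rfloor$. Let these belong to the symbols with
indices $i+1,\dots,i+3G\le J$. There are $R^{O(1)}$ choices for $k$, for
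$i$, and for the positions at which $B_0$ and $B$ begin. Fix these choices.
Then $\la_0$ and the current terms of the recurrence are determined by
$\sigma_1,\dots,\sigma_i$.

We claim that, given any past from this point on, the next three lists
consist entirely of rises with probability at most $1-c$. Take the two
strings given by (S3) for $\omega=yx^5y$ and $\omega=yx^6y$. Each has
conditional probability at least $c$. The first chain of links contains a
link of height $5$ and none of height $6$, and the second contains one of
height $6$ and none of height $5$. So neither is an initial segment of the
other. At the first place where they differ, the two links begin with the
same letter and have height at most $6$. As $k>12$, their residues are
different, so one of them is not a rise. This proves the claim.

The violation thus has probability at most $R^{O(1)}(1-c)^G$. Since
$G\ge R^{1/2000}$, an application of (S1) completes the proof.
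\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop:good}$ in the settings
{\rm(a)} and {\rm(b)}]
Take $\Gamma=F$, and let $\Phi$ be the identity. By Proposition
\ref{prop:source}, it is enough to construct a source.

For a reduced word $u$, let $\ell(u)$ be its word length in (a). In (b),
let $\ell(u)=\dist(o,uo)$, where $o$ is a point of the hyperbolic plane.
The orbit map is a quasi-isometric embedding of the Cayley tree, so the
Morse lemma gives
\begin{equation}\label{add}
\ell(uu')=\ell(u)+\ell(u')+O(1)\quad\text{if $uu'$ is reduced.}
\end{equation}
It follows that $\ell(w)=\|w\|+O(1)$ for cyclically reduced $w$.

There is a probability measure $\mu$ on infinite reduced words such that
the cylinder $[u]$ of words beginning with $u$ satisfies
$$
\mu[u]\asymp e^{-\delta\ell(u)} .
$$
In (a) this is the uniform measure. In (b) it is the Patterson--Sullivan
measure, and the estimate is the shadow lemma \cite{Su}, \cite{Co}.

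An infinite word has $O(1)$ prefixes with $\ell$ in a given unit interval.
So an event $E$ contains $O(e^{\delta n}\mu(E))$ cylinders $[u]$ with
$\ell(u)\in[n,n+1]$. Summing over $n$, we get
\begin{equation}\label{transfer}
\#\{u:\ \ell(u)\le R+O(1),\ [u]\subset E\}=O(e^{\delta R}\mu(E)).
\end{equation}

Put $\kappa=\delta\|x\|$. Let the symbols be the links, each being its own
list. Let $\sigma_1,\sigma_2,\dots$ be the links of a $\mu$-random word
conditioned to begin with a main letter. By \eqref{add}, given a past
ending in the letter $s$, the next link is $(s,a,s')$ with probability
$\asymp e^{-\kappa|a|}$. This gives (S2). It also gives (S3), with the
string formed by $(s,1,s_0)$, the links of $\omega$, and $(s_j,1,y)$.

Let $\cC'_R$ consist of the classes with $\|\ga\|\ge R/2$ that contain no
subword $x^{\pm\lceil2T\rceil}$. By \eqref{transfer} and \eqref{count}, the
remaining classes have proportion $O(1/R)$. The code of $\ga\in\cC'_R$ is
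its chain of links, and its length lies between $cR/T$ and $O(R)$. Finally,
(S1) follows from \eqref{count} and from \eqref{transfer} applied to the
words $s_0x^{a_0}\cdots s_{N-1}x^{a_{N-1}}s_0$.
\end{proof}

\section{Closed surfaces}\label{sec:closed}

It remains to prove Proposition \ref{prop:good} in the setting (c). We map
the surface group to a free group by twisting and then folding, as in
Baumslag's proof that surface groups are residually free \cite{Ba}. The
amount of twisting will grow slowly with $R$.

\subsection{Codes}

Write $X$ as the topological double of a surface $\Sigma$ of genus
$\lfloor r/2\rfloor$, with one boundary circle if $r$ is even and two if
$r$ is odd. We may assume that these circles are geodesics of $X$. They cut
$X$ into two halves $X^+$ and $X^-$.

The group $F=\pi_1(\Sigma)$ has rank $r$. Choose its basis so that the
boundary words $c_e$ are as follows. For even $r$, $c_1=[x,y]\cdots$ is the
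standard product of commutators. For odd $r$, $c_2$ is the last generator,
and $c_1$ is the standard product of commutators of the others, multiplied
by $c_2$. Each $c_e$ is cyclically reduced and contains a main letter, and
no power of it contains $x^{\pm2}$.

Call the translates of the axes of the $c_e$ in the Cayley tree
\emph{lines}. Distinct lines have bounded overlap. Choose a shortest
representative $u$ of each double coset
$\langle c_e\rangle g\langle c_{e'}\rangle$, omitting the trivial one when
$e=e'$. Every element of this double coset is uniquely of the form
$c_e^m\,u\,c_{e'}^{m'}$, and by minimality of $u$ only $O(1)$ letters
cancel in this product.

Let $\ell^\pm$ be the displacement functions of $F$ defined by the halves
$X^\pm$, as in Section \ref{sec:gen}. By \eqref{add},
\begin{equation}\label{arc}
\ell^\pm(c_e^m\,u\,c_{e'}^{m'})
=|m|\,\|c_e\|+\ell^\pm(u)+|m'|\,\|c_{e'}\|+O(1).
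\end{equation}
The halves are convex cocompact of infinite covolume, so their critical
exponents are less than $1$ (see \cite{Pa}, \cite{Su}). Thus for some
$\eta>0$,
\begin{equation}\label{gap}
\sum_{g\in F}e^{-(1-\eta)\ell^\pm(g)}<\infty .
\end{equation}
Let $\kappa$ be the smaller of the geodesic lengths of $x$ in $X^+$ and in
$X^-$.

A \emph{symbol} is a tuple $(\ep,e,m,u,e')$, where $\ep=\pm1$, $m\in\BZ$,
and $u$ is one of the chosen representatives for the pair $e,e'$. It
describes a path which enters $X^\ep$ through the circle $e$ and follows
$c_e^mu$ to the circle $e'$. A sequence of symbols is \emph{admissible} if
the signs alternate and each symbol starts at the circle where the previous
one ends. By Bass--Serre theory \cite{Se}, the conjugacy classes of
$\Gamma$ not carried by a half correspond bijectively to admissible cyclic
sequences. These sequences are the codes.

\subsection{The homomorphism}

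Put $n=\lceil(\log R)^3\rceil$. Let $\Phi\colon\Gamma\to F$ be induced by
the $2n$-th power of the Dehn twist about the circles, followed by the fold
$X\to\Sigma$. With suitable directions of twisting, a class with code
$(\ep_j,e_j,m_j,u_j,e_{j+1})_j$ is sent to the class of
\begin{equation}\label{Phi}
\prod_j c_{e_j}^{\,2n\ep_j+m_j}\,u_j .
\end{equation}
If $r=2$, the hyperelliptic involution is the double of the elliptic
involution of $\Sigma$. It commutes with the twist and with the fold, which
proves assertion (iii) of Proposition \ref{prop:good}.

Call a symbol \emph{small} if $|m|+|u|\le(\log R)^2$. The \emph{piece} of a
small symbol is the reduced form of
$$
c_e^{\,\ep n+m}\,u\,c_{e'}^{-\ep n}.
$$
It begins with $c_e^{\ep}$ and ends with $c_{e'}^{-\ep}$. So if all symbols
of a code are small, their pieces fit together without cancellation into
the cyclic word \eqref{Phi}.

The \emph{list} of a small symbol consists of the links whose first letter
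lies in its piece. The last of these is completed by the beginning of
$c_{e'}^{-\ep}$, so the list depends only on the symbol. It has at most
$\Lambda$ links. Its first and last main letters depend only on $\ep,e,e'$.
To a symbol which is not small we assign a single link of height $1$ with
these first and last letters.

\begin{lemma}\label{lem:inj}
A code consisting of small symbols is determined by the conjugacy class of
its image \eqref{Phi}.
\end{lemma}

\begin{proof}
The axis of \eqref{Phi} in the Cayley tree follows a sequence of lines,
each for at least $n$ edges. Between two successive ones it travels
$O((\log R)^2)$ edges. Since distinct lines have bounded overlap, every
other line shares only $O((\log R)^2)$ edges with the axis. So the sequence
of lines is determined by the axis. It gives the labels $e_j$ and the
double cosets of the $u_j$, and then the exponents $2n\ep_j+m_j$. These
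determine $\ep_j$ and $m_j$.
\end{proof}

\subsection{The source}

The circles lift to a family of disjoint geodesics in the hyperbolic plane,
called \emph{walls}. The distances between walls are bounded away from
zero. Mark a point on each circle, and mark all its lifts. The marked
points on the boundary of a lift of $X^\ep$ are labelled by pairs $(e,g)$
with $g\in F$. The distance from $(e,1)$ to $(e',g)$ is
$\ell^\ep(g)+O(1)$.

Choose at random one marked point $o_0$ from a fixed set of orbit
representatives, and then a ray from $o_0$ with uniformly distributed
direction. By \eqref{gap}, the limit sets of the halves have measure zero.
So the ray almost surely crosses infinitely many walls
$Z_0\ni o_0,\ Z_1,\ Z_2,\dots$

Suppose that $o_{i-1}\in Z_{i-1}$ has been defined. Label the marked points
around the next region so that $o_{i-1}=(e,1)$. The wall $Z_i$ contains a
unique point $(e',c_e^mu)$ with $u$ a chosen representative. Call this
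point $o_i$, and put $\sigma_i=(\ep,e,m,u,e')$, where $\ep$ is the sign of
the region.

By \eqref{arc}, the orthogonal projection of $Z_{i-1}$ to $Z_i$ lies within
$O(1)$ of $o_i$. The same then holds for the projection of the half-plane
behind $Z_{i-1}$. Hence
\begin{equation}\label{walls}
\dist(o_0,\zeta)=\dist(o_0,o_i)+\dist(o_i,\zeta)+O(1)
\end{equation}
for every point $\zeta$ on or beyond $Z_i$.

The probability of a given admissible string $\sigma_1,\dots,\sigma_i$ is
proportional to the angle under which $Z_i$ is seen from $o_0$. It is
therefore $\asymp e^{-\dist(o_0,Z_i)}\asymp e^{-\dist(o_0,o_i)}$. By
\eqref{walls}, given any past,
\begin{equation}\label{next}
\Prob\bigl(\text{the next symbol is }(\ep,e,m,u,e')\bigr)
\asymp e^{-\ell^\ep(c_e^mu)}
\end{equation}
for every admissible continuation.

\begin{proof}[Proof of Proposition $\ref{prop:good}$ in the setting
{\rm(c)}]
We check that the above data form a source.

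\medskip

{\bf Step 1. Condition (S1) and the set $\cC'_R$.}

\medskip

Let $\sigma_1,\dots,\sigma_J$ be the code of $\ga$, cut open. Applying
\eqref{walls} to its periodic continuation gives
$\dist(o_0,o_J)=\|\ga\|+O(1)$. So this string has probability
$\asymp e^{-\|\ga\|}$. A ray crosses $O(1)$ walls whose distance from $o_0$
lies in a given unit interval. As in \eqref{transfer}, at most
$O(e^R\Prob(E))$ classes in $\cC_R$ fall into an event $E$. With
\eqref{count}, this proves (S1).

Let $\cC'_R$ consist of the classes with $\|\ga\|\ge R/2$ which are not
carried by a half and whose codes contain only small symbols. By
\eqref{gap}, $O(e^{(1-\eta)R})$ classes are carried by a half. By
\eqref{gap} and \eqref{next}, the first symbol fails to be small with
probability $O(\exp(-c(\log R)^2))$. So the complement of $\cC'_R$ has
proportion $O(1/R)$. The codes of classes in $\cC'_R$ have length between
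$cR/(\log R)^2$ and $O(R)$.

\medskip

{\bf Step 2. Condition (S2).}

\medskip

The powers of the $c_e$ contain no $x^{\pm2}$. So a link of height at least
$h\ge5$ in a list comes from a subword $x^a$ of $u$ with $|a|\ge h-2$. If
there are $j$ such links, then $u=u_0x^{a_1}u_1\cdots x^{a_j}u_j$ without
cancellation, and $|a_i|\ge h_i-2$ after reordering the $h_i$. Sum
\eqref{next} over $m$, the $u_i$ and the $a_i$, using \eqref{add},
\eqref{arc} and \eqref{gap}. The result is
$O(e^{-\kappa(h_1+\dots+h_j)})$.

\medskip

{\bf Step 3. Condition (S3).}

\medskip

Given $\ep$, $e$ and $\omega$, put $g=x^3\omega x^3$. Let
$\sigma(\omega)=(\ep,e,0,u,e)$, where $u$ represents
$\langle c_e\rangle g\langle c_e\rangle$. Since $|g|=O(\log R)$, this
symbol is small, and its piece is the reduced form of $c_e^{A}gc_e^{B}$
with $A,B\ne0$. At most one letter cancels at each end of $g$. So its list
contains the chain $\omega$, and all its other links have height at most
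$4$.

By \eqref{arc} and \eqref{next}, the conditional probability of
$\sigma(\omega)$ is at least $ce^{-\ell^\ep(g)}$. In the half where $x$ has
length $\kappa$, this is at least $ce^{-\kappa\sum|a_i|}$. One of the next
two symbols belongs to that half. Use $\sigma(\omega)$ there, and use
symbols $\sigma(y)$ for the remaining $j+1$ steps. This proves (S3).

\medskip

Let $\cG_R$ be the set of $\ga\in\cC'_R$ for which $\Phi(\ga)$ is regular.
Assertion (i) follows from Proposition \ref{prop:source}, and assertion
(ii) from Lemma \ref{lem:inj}. Assertion (iii) was checked above.
\end{proof}

\section{Concluding remarks}\label{concl}

Theorem \ref{main} has a consequence for the question, discussed in
\cite{LLM}, whether non-conjugate words can have the same trace on $\SL(n)$
for $n\ge3$. Such words are also equivalent on $\SL(2)$. A nontrivial word
and its inverse have different traces on $\SL(n)$, because word maps are
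dominant \cite{Bo}. So in a free group of rank at least three, a rigid
class is determined uniquely by its trace on $\SL(3)$. The classes
occurring in such pairs, if there are any, have density zero.

Several problems are not reached by our method:
\begin{itemize}
\item[(i)] surfaces with cusps, since the representations $\rho_\la$ need
not keep peripheral elements parabolic;
\item[(ii)] individual surfaces, for example non-arithmetic ones with
algebraic traces, which Corollary \ref{cor:spec} need not cover;
\item[(iii)] the true size of the set of non-rigid classes.
\end{itemize}

As to (iii), we made no attempt to optimize the exponent $1/20$. The
argument cannot give more than a power saving, because conditions
(R1)--(R3) fail with polynomially small probability. On the other hand, the
known constructions of equivalent words require a special structure along
the whole word. This suggests the following.

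\begin{conj}
In each of the settings {\rm(a), (b), (c)} there is $\delta'<\delta$ such
that $\cC_R$ contains only $O(e^{\delta'R})$ classes which are not rigid.
\end{conj}

\begin{thebibliography}{BGGS}

\bibitem[An]{An} J. W. Anderson, \emph{Variations on a theme of Horowitz},
in: Kleinian Groups and Hyperbolic 3-Manifolds (Warwick, 2001), London
Math. Soc. Lecture Note Ser. 299, Cambridge Univ. Press, 2003, 307--341.

\bibitem[BG]{BG} T. Bandman, S. Garion, \emph{Surjectivity and
equidistribution of the word $x^ay^b$ on $\mathrm{PSL}(2,q)$ and
$\SL(2,q)$}, Internat. J. Algebra Comput. 22 (2012); arXiv:1106.1619.

\bibitem[BK]{BK} T. Bandman, B. Kunyavski\u\i, \emph{Criteria for
equidistribution of solutions of word equations on $\SL(2)$}, J. Algebra
382 (2013), 282--302; arXiv:1201.5260.

\bibitem[Ba]{Ba} G. Baumslag, \emph{On generalised free products}, Math. Z.
78 (1962), 423--438.

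\bibitem[BGGS]{BGGS} E. Bogomolny, B. Georgeot, M.-J. Giannoni, C. Schmit,
\emph{Arithmetical chaos}, Phys. Rep. 291 (1997), 219--324.

\bibitem[Bo]{Bo} A. Borel, \emph{On free subgroups of semi-simple groups},
Enseign. Math. 29 (1983), 151--164.

\bibitem[Bu]{Bu} P. Buser, \emph{Geometry and Spectra of Compact Riemann
Surfaces}, Birkh\"auser, 1992.

\bibitem[Co]{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le
bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159
(1993), 241--270.

\bibitem[FS]{FS} J. Fr\"ohlich, T. Spencer, \emph{Absence of diffusion in
the Anderson tight binding model for large disorder or low energy}, Comm.
Math. Phys. 88 (1983), 151--184.

\bibitem[GR]{GR} D. Ginzburg, Z. Rudnick, \emph{Stable multiplicities in
the length spectrum of Riemann surfaces}, Israel J. Math. 104 (1998),
129--144.

\bibitem[Ha]{Ha} Y. Hao, \emph{On trace set of hyperbolic surfaces and a
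conjecture of Sarnak and Schmutz}, preprint, 2024.

\bibitem[Ho]{Ho} R. D. Horowitz, \emph{Characters of free groups
represented in the two-dimensional special linear group}, Comm. Pure Appl.
Math. 25 (1972), 635--649.

\bibitem[Ka]{Ka} I. Kapovich, \emph{On quantitative aspects of trace
polynomials}, arXiv:2605.25265.

\bibitem[KLSS]{KLSS} I. Kapovich, G. Levitt, P. Schupp, V. Shpilrain,
\emph{Translation equivalence in free groups}, Trans. Amer. Math. Soc. 359
(2007), 1527--1546.

\bibitem[La]{La} S. P. Lalley, \emph{Renewal theorems in symbolic dynamics,
with applications to geodesic flows, noneuclidean tessellations and their
fractal limits}, Acta Math. 163 (1989), 1--55.

\bibitem[LLM]{LLM} S. Lawton, L. Louder, D. B. McReynolds, \emph{Decision
problems, complexity, traces, and representations}, Groups Geom. Dyn. 11
(2017), 165--188; arXiv:1312.1261.

\bibitem[Le]{Le} C. J. Leininger, \emph{Equivalent curves in surfaces},
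Geom. Dedicata 102 (2003), 151--177.

\bibitem[Pa]{Pa} S. J. Patterson, \emph{The limit set of a Fuchsian group},
Acta Math. 136 (1976), 241--273.

\bibitem[Ra]{Ra} B. Randol, \emph{The length spectrum of a Riemann surface
is always of unbounded multiplicity}, Proc. Amer. Math. Soc. 78 (1980),
455--456.

\bibitem[RBC]{RBC} A. S. Rapinchuk, V. V. Benyash-Krivetz, V. I.
Chernousov, \emph{Representation varieties of the fundamental groups of
compact orientable surfaces}, Israel J. Math. 93 (1996), 29--71.

\bibitem[Se]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Su]{Su} D. Sullivan, \emph{The density at infinity of a discrete
group of hyperbolic motions}, Publ. Math. IH\'ES 50 (1979), 171--202.

\end{thebibliography}

\end{document}
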